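\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,booktabs,tabularx}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Defn}[Theorem]{Definition}
\newtheorem{THEOREM}{Theorem}
\renewcommand{\theTHEOREM}{\Alph{THEOREM}}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\AB}{\mathcal{AB}}
\newcommand{\U}{\mathfrak U}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\bd}{\mathbf d}
\newcommand{\bchi}{\boldsymbol\chi}
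\newcommand{\hf}{\frac12}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Vect}{Vec}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Simple Brauer categorifications]
{Simple Brauer categorifications: classification via $\imath$-Kac--Moody $2$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the simple module categories over the affine Brauer category, over the complex numbers and with no restriction on the spectrum of the dot. Each has a combinatorial label, built from Lusztig symbols and from extremal weights of $\mathfrak{sl}_\infty$. Those with a given label correspond to the subgroups of an explicit elementary abelian $2$-group, equipped with a class in degree two cohomology. If the spectrum lies in $\hf\Z$, then a simple module category satisfies every relation that holds on the representations of some orthosymplectic Lie superalgebra.

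Both results follow from an analogue of Rouquier's theorem on minimal categorifications, which we prove for the $\imath$-Kac--Moody $2$-categories of quasi-split type AIII, in finite and in infinite rank. The main step is an estimate, derived from the relative hard Lefschetz theorem, which bounds the cells acting on a simple module category in terms of a single endomorphism algebra.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of the force of categorical Kac--Moody actions comes from their rigidity. Chuang and Rouquier \cite{CR} for $\mathfrak{sl}_2$, and Rouquier \cite{Ro} in general, proved that a simple $2$-representation with a highest weight is determined by that weight. It is realized by the projective modules over cyclotomic quiver Hecke algebras \cite{KK}. In type $A$, this theorem is what turns the existence of an action on a category into information about that category.

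This paper proves the corresponding theorem for the affine Brauer category $\AB$ of Rui and Song \cite{RS}, which acts on the modules over orthogonal, symplectic and orthosymplectic Lie (super)algebras. Gao, Rui and Song \cite{GRS} showed that its actions with half-integral spectrum are governed by the type AIII $\imath$-Kac--Moody $2$-category of Bao--Shan--Wang--Webster \cite{BSWW}. The integral case is treated in \cite{GRSW}. Arbitrary spectra are treated by Brundan, Savage and Webster \cite{BSW}, using the $2$-categories of Brundan--Wang--Webster \cite{BWW}. The simple modules of cyclotomic Brauer categories have since been related to $\imath$-canonical bases \cite{CB}.

These results convert one kind of action into another, and leave open the question of which actions exist. Rouquier's argument does not answer it. The generators categorify the elements $f_i+e_{-i}$, so there are no highest weight objects in his sense. Moreover, the cyclotomic categories need not be simple. Already the Brauer category with an integer parameter has an infinite descending chain of ideals \cite{CH}.

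To state the answer, we fix some terminology. Module categories are $\C$-linear, additive and idempotent complete, with finite-dimensional morphism spaces. A nonzero module category is \emph{simple} if it has no proper nonzero ideal that is stable under the action. Every indecomposable object of a module category, for instance of a locally finite Abelian one, determines a simple subquotient (Lemma~\ref{top}).

A \emph{tail} is a sequence $\chi=(\chi_1,\chi_2,\dots)$ of non-negative integers such that $\chi_j+\chi_{j+1}\ge1$ for all $j$, with equality for $j\gg0$. With the convention $\chi_0=1$, put
\[
s(\chi)=\#\{j\ge1\mid \chi_{j-1}\chi_j\neq0\}.
\]
We call the cosets $\Z$ and $\hf+\Z$ of $\Z$ in $\C$ \emph{special}. From every other pair $\pm C$ of cosets we choose one, and call it \emph{generic}. For generic $C$, let $X_C=\bigoplus_{i\in C}\Z\Lambda_i$ be the weight lattice of $\mathfrak{sl}_\infty$. The level $\ell$, which is the sum of the coefficients of a weight, is constant on Weyl group orbits.

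A \emph{label} is a tuple
\[
\bchi=\bigl(\chi_0^+,\chi_0^-;\ \chi_{1/2}^+,\chi_{1/2}^-;\ (o_C)_{C\text{ generic}}\bigr)
\]
of four tails and of Weyl group orbits $o_C\subset X_C$, almost all equal to $\{0\}$, such that $s(\chi_0^+)+s(\chi_0^-)$ is even and $s(\chi_{1/2}^+)+s(\chi_{1/2}^-)$ is odd. Define $k(\bchi)$ by
\[
2k(\bchi)+1=s(\chi_0^+)+s(\chi_0^-)+s(\chi_{1/2}^+)+s(\chi_{1/2}^-).
\]
The label is \emph{even} if $s(\chi_0^+)+s(\chi_{1/2}^+)+\sum_C\ell(o_C)$ is even.

\begin{THEOREM}\label{A}
The equivalence classes of simple module categories over $\AB$ are in bijection with the triples $(\bchi,A,\psi)$, where $\bchi$ is an even label, $A$ is a subgroup of $(\Z/2)^{k(\bchi)}$, and $\psi\in H^2(A,\C^\times)$. In particular, exactly $\prod_{j=0}^{k(\bchi)-1}(2^j+1)$ of them have label $\bchi$.
\end{THEOREM}

The label is canonical, while the pair $(A,\psi)$ depends on choices made once for each label. For example, $\Rep O(N)$ and $\Rep SO(N)$ are the two simple module categories belonging to a label with $k(\bchi)=1$.

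Our second result identifies the Lie-theoretic origin of these categories. It is in the spirit of Deligne's theorem on tensor categories \cite{De}. Deligne assumes that every object is annihilated by a Schur functor, whereas here such vanishing is a conclusion.

\begin{THEOREM}\label{B}
Let $\cM$ be a simple module category over $\AB$ whose dot spectrum is contained in $\hf\Z$. There are $M,N\ge0$, determined by the label of $\cM$, such that every morphism of $\AB$ which acts as zero on all $\mathfrak{osp}(M|2N)$-supermodules acts as zero on $\cM$. In particular, some Schur functor of the generating endofunctor vanishes on $\cM$.
\end{THEOREM}

We deduce both theorems from a classification on the $\imath$-Kac--Moody side. In infinite rank this is Theorem~\ref{infinite}. In finite rank it takes the following form.

\begin{THEOREM}\label{Cfin}
Let $n\ge2$, and consider the $\imath$-Kac--Moody $2$-category of quasi-split type AIII attached to the weight lattice of $\mathfrak{sl}_n$. Its simple $2$-representations with nilpotent dots are in bijection with the triples $(\chi,A,\psi)$, where $\chi\in\N^{n-1}$ has no two adjacent zeros, $A$ is a subgroup of $(\Z/2)^k$ with $k=\lfloor n/2\rfloor-\#\{j\mid\chi_j=0\}$, and $\psi\in H^2(A,\C^\times)$.
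\end{THEOREM}

Table~\ref{tab} sets Theorem~\ref{Cfin} beside its type $A$ counterpart.

\begin{table}[ht]
\small
\caption{Simple $2$-representations in finite rank.}\label{tab}
\begin{tabularx}{\textwidth}{@{}lXX@{}}
\toprule
& Type $A$ & Type AIII\\
\midrule
Two-sided cells & Dominant weights & Dominant weights with no two adjacent zeros\\
Group of a cell & Trivial & $(\Z/2)^k$\\
Number for each cell & $1$ & $1,2,6,30,270,\dots$\\
\bottomrule
\end{tabularx}
\end{table}

The closest earlier work is the classification of simple transitive $2$-representations of Soergel bimodules for finite Coxeter groups by Mackaay, Mazorchuk, Miemietz, Tubbenhauer and Zhang \cite{MMMTZ}. We use its main structural result, together with the description of asymptotic categories by Bezrukavnikov, Finkelberg and Ostrik \cite{BFO}. The idea of comparing the type AIII $2$-category with Hecke categories of type $B$ is due to \cite{BSWW}, where it is carried out with flag varieties for odd $n$. The apex \cite{CM} and the reduction to an $H$-cell \cite{MMMZ} come from the finitary theory of Mazorchuk and Miemietz \cite{MM}, which has been extended to some infinite settings in \cite{Mac,MMV}. In our situation the cells form infinite ascending chains, so the existence of an apex has to be proved.

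The proof runs as follows. The part of the $2$-category generated by a finite set of colors does not see the weight outside that set. We may therefore change the weight there, and let this part act on category $\cO$ for $\mathfrak{so}_{2d+1}$ with $d$ large. This change is not visible in the presentation of $\AB$, and it is the reason why the bridge of \cite{GRS,BSW} is needed. It identifies each cell with a cell of a classical Weyl group. The relative hard Lefschetz theorem then shows that, for an indecomposable object $X$ of a simple module category, a chain of cells acting nontrivially above the weight of $X$ has at most $\dim\End(X)$ terms. This bound does not depend on the set of colors, so an apex exists in infinite rank. Finally, truncated induction of symbols shows that the $H$-cells stabilize as the set of colors grows.

Section~2 contains formal results on simple module categories. Section~3 recalls the $2$-category and its relation with $\AB$. Section~4 makes the comparison with projective functors, and Section~5 determines the two-sided cells. Theorems~\ref{A} and~\ref{Cfin} are proved in Section~6, and Theorem~\ref{B} in Section~7.

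\section{Simple module categories}

This section adapts some arguments of \cite{MM,MMMZ} to $2$-categories with no finiteness assumptions. All categories are $\C$-linear, additive and essentially small, and $2$-categories may be weak. A $2$-category $\fC$ is \emph{rigid} if every $1$-morphism $F$ has a two-sided adjoint $F^*$. We write $\add$ for closure under finite direct sums and summands.

\begin{Defn}
A \emph{$\fC$-module} is a $2$-representation $\cM=(\cM_\lambda)$ on idempotent complete categories with finite-dimensional morphism spaces. It is \emph{simple} if it is nonzero and its only $\fC$-stable ideals are $0$ and $\cM$.
\end{Defn}

For an object $X$, let $\langle X\rangle=\add\{FX\}$ be the submodule that it generates. If $\cM$ is simple and $X\ne0$, then $\id_X$ generates all morphisms, so $\langle X\rangle=\cM$.

\begin{Lemma}\label{top}
Let $X$ be indecomposable. Then $\langle X\rangle$ has a largest stable ideal not containing $\id_X$, and the quotient $\cL(X)$ by this ideal is simple.
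\end{Lemma}

\begin{proof}
Since $\End(X)$ is local, a sum of ideals not containing $\id_X$ does not contain $\id_X$. A nonzero stable ideal of the quotient contains $\id_X$, and hence everything.
\end{proof}

\begin{Lemma}\label{corner}
Let $\lambda$ be an object of a rigid $2$-category $\fC$. Then $\cM\mapsto\cM_\lambda$ is a bijection, on equivalence classes, from simple $\fC$-modules with $\cM_\lambda\ne0$ to simple $\fC(\lambda,\lambda)$-modules.
\end{Lemma}

\begin{proof}
A $\fC(\lambda,\lambda)$-stable ideal of $\cM_\lambda$ generates a $\fC$-stable ideal with the same $\lambda$-component. Thus $\cM_\lambda$ is simple.

Given a $\fC(\lambda,\lambda)$-module $\cN$, consider the pairs $(F,Y)$, where $F$ has source $\lambda$ and $Y\in\cN$. Put
\begin{equation}\label{mate}
\Hom\bigl((F,Y),(G,Z)\bigr)=\Hom_{\cN}(Y,F^*GZ).
\end{equation}
Composition is defined by the counits of adjunction, and the action on morphisms by the units. The additive Karoubi envelope is a $\fC$-module $\operatorname{Ind}\cN$ whose $\lambda$-component is $\cN$. If $\cM$ is simple and $\cM_\lambda\ne0$, then $(F,Y)\mapsto FY$ defines an equivalence $\operatorname{Ind}\cM_\lambda\simeq\cM$. Finally, a nonzero morphism $FY\to GZ$ generates its nonzero mate $Y\to F^*GZ$. Hence every nonzero stable ideal of $\operatorname{Ind}\cN$ meets $\cN$, and $\operatorname{Ind}\cN$ is simple when $\cN$ is.
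\end{proof}

\begin{Cor}\label{sandwich}
Let $D\colon\lambda\to\lambda$ satisfy $D^*\cong D$, and let $\fB=\add\{1_\lambda,DFD\}$, where $F$ runs over $\fC(\lambda,\lambda)$. Then $\cM\mapsto\add(D\cM_\lambda)$ is a bijection from simple $\fC$-modules not annihilated by $D$ to simple $\fB$-modules not annihilated by $DD$.
\end{Cor}

\begin{proof}
Adjoin to $\fC$ a second copy $*$ of $\lambda$. Allow as $1$-morphisms $*\to\mu$ those in $\add\{FD\}$, as $1$-morphisms $\mu\to *$ those in $\add\{DF\}$, and as $1$-morphisms $*\to*$ those in $\fB$. Keep all $2$-morphisms. The resulting $2$-category is rigid. The module induced from $\cM_\lambda$ has $*$-component $\add(D\cM_\lambda)$. In a simple module, the components at $\lambda$ and $*$ are both nonzero exactly when $DD$ acts nontrivially on one of them. Also $D$ is a summand of $DDD$. Now apply Lemma~\ref{corner} at $\lambda$ and at $*$.
\end{proof}

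\begin{Lemma}\label{nilideal}
A $2$-ideal $K$ which is nilpotent under vertical composition annihilates every simple module $\cM$.
\end{Lemma}

\begin{proof}
Let $K^j\cM$ be the stable ideal generated by the morphisms $g_Y$ with $g\in K^j$. If $K\cM\ne0$, then every $\id_Y$ has the form $\sum a\circ f_Z\circ b$ with $f\in K$. For $g\colon G\to G'$ in $K^j$, naturality gives $g_Y=\sum G'(a)\circ(g*f)_Z\circ G(b)$. The horizontal composite $g*f$ lies in $K^{j+1}$. Hence $K\cM=K^2\cM=\dots=0$, a contradiction.
\end{proof}

Suppose that $1$-morphisms decompose uniquely into indecomposables. For indecomposable $F,G$, write $F\le G$ if $G$ is a summand of some $F'FF''$. Define $\le_L$ and $\le_R$ in the same way, using only $F'F$ or only $FF''$. The equivalence classes are the two-sided, left and right \emph{cells}. An \emph{$H$-cell} is a nonempty intersection of a left and a right cell. It is \emph{diagonal} if it is stable under $F\mapsto F^*$.

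The \emph{apex} of a module is the greatest two-sided cell acting nontrivially, if there is one. For a simple module, the cells acting nontrivially form a directed set. Indeed, let $FX\neq0$ and $F'X'\ne0$, with $X$ indecomposable. Then $X$ is a summand of some $GF'X'$, so a summand of $FGF'$ acts nontrivially.

\section{The $\imath$-Kac--Moody $2$-category}

Here we state the results of \cite{BWW,GRS,BSW} that we use, and derive some finiteness properties.

\subsection{Conventions}
The set of colors is $\C$, with involution $i\mapsto-i$ and Cartan matrix $a_{ij}=2\delta_{ij}-\delta_{i,j+1}-\delta_{i,j-1}$. Let $X^\imath$ be the quotient of $\bigoplus_{i}\Z\Lambda_i$ by the elements $\Lambda_i+\Lambda_{-i}$. The class $\lambda$ of $\sum h_i\Lambda_i$ is determined by the integers $\lambda_i=h_i-h_{-i}$ and by $h_0$ modulo $2$. It is \emph{even} if $\sum h_i$ is even. In $X^\imath$, put
\[
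\varepsilon_p=\Lambda_{p+\hf}-\Lambda_{p-\hf}=\varepsilon_{-p},\qquad \alpha_i=\varepsilon_{i-\hf}-\varepsilon_{i+\hf}.
\]

The graded $2$-category of \cite{BWW}, with the normalizations of \cite{BSW}, has object set $X^\imath$. Its $1$-morphisms are generated by $B_i\colon\lambda\to\lambda-\alpha_i$, and we call their products \emph{words}. We need the following facts from \cite{BWW}.

\begin{itemize}
\item[(U1)] Cups and caps make $B_i$ biadjoint to $B_{-i}$. The dots, which have degree $2$, and the crossings satisfy the quiver Hecke relations up to terms that factor through shorter words.
\item[(U2)] The bubbles of color $i$ form a series $O_i(u)\in1+u^{-1}\End(1_\lambda)[[u^{-1}]]$, almost all of whose coefficients are multiples of dotted circles. One has $O_i(u)O_{-i}(-u)=1$. Moving $O_i(u)$ across a strand of color $j$ with dot $x$ multiplies it by $(1-x/u)^{a_{ij}}(1+x/u)^{-a_{-i,j}}$.
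\item[(U3)] The commutative algebra $\End(1_\lambda)$ is generated by the bubbles, subject only to the quadratic relation in (U2). The $2$-morphisms between two words form a free $\End(1_\lambda)$-module, with a basis of dotted reduced matching diagrams.
\item[(U4)] The Grothendieck ring of the graded Karoubi envelope is the integral form of the modified $\imath$quantum group, generated by the divided and $\imath$divided powers.
\end{itemize}

Let $\U$ be the graded Karoubi envelope, with grading shifts of $1$-morphisms identified. Its modules are not assumed to be graded. For indecomposable $F$, the algebra $\End(F)$ has a unique maximal homogeneous ideal $\fm_F$. By (U3), there are no $2$-morphisms between words whose lengths differ modulo $2$. So every indecomposable $1$-morphism has a \emph{parity}.

A $\U$-module is \emph{nilpotent} if, for each object $X$, the dot is nilpotent on every $B_iX$, and $B_iX=0$ for almost all $i$.

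\begin{Lemma}\label{degree}
Let $X$ be an object of a nilpotent module. For any $1$-morphisms $F,G$, all $2$-morphisms $F\to G$ of sufficiently large degree vanish on $X$. If $F$ is indecomposable and $FX\neq0$, then the kernel of $\End(F)\to\End(FX)$ lies in $\fm_F$.
\end{Lemma}

\begin{proof}
Each $O_i(u)$ acts on $X$ as a polynomial in $u^{-1}$, and almost all of them act as $1$. These polynomials are invertible by (U2), so their nonconstant coefficients are nilpotent. The first assertion follows from (U3). The second follows because $\fm_F$ becomes nilpotent once all elements of large degree are set to zero.
\end{proof}

For a subquotient of $\U$, we call a module nilpotent if it has the first property in Lemma~\ref{degree}.

\subsection{The affine Brauer category}
The monoidal category $\AB$ is generated by an object $E$, together with a dot, a crossing, a cup and a cap; see \cite{RS} and \cite[Section~2]{GRS}. Let $\mathsf O(u)=u-\hf+\sum_{r\ge0}\omega_ru^{-r}$, where $\omega_r$ is the circle with $r$ dots. The next theorem is due to \cite{BSW}, extending \cite{GRS}; see also \cite{GRSW}.

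\begin{Theorem}\label{bridge}
An $\AB$-module is the same thing as a nilpotent $\U$-module whose weights are even. The correspondence has the following properties.
\begin{itemize}
\item[(1)] The functor $B_i$ is the generalized $i$-eigenspace of the dot on $E$.
\item[(2)] Fix two words and finitely many objects in any such modules. Then the $2$-morphisms of $\U$ between these words, and the corresponding components of the morphisms of $\AB$, induce the same families of morphisms on these objects.
\item[(3)] Suppose that $\mathsf O(u)$ acts on an indecomposable object of weight $\lambda$ by $o(u)\in\C(u)$, modulo nilpotents. Then $\lambda_i=-\ord_{u=i}\bigl(o(u)/(u-\hf)\bigr)$ for $i\ne0$.
\end{itemize}
\end{Theorem}

The references phrase the correspondence for Abelian categories. It comes from an identification of $\AB$ with a dense subcategory of a completion of $\U$, and (2) expresses this density. The formulas in both directions involve only spectral projections and power series in nilpotent endomorphisms of the objects $E^mX$. They therefore apply to modules in our sense. By (1), the two actions have the same stable ideals.

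\subsection{Windows}
A \emph{window} is a finite set $S=-S\subset\C$ that meets each coset of $\Z$ in an interval, possibly empty. Let $\U_S\subset\U$ consist of the sums of summands of words with colors in $S$, together with all $2$-morphisms between them. It is the disjoint union of its restrictions $\U_{S,\Theta}$ to the cosets $\Theta$ of $\sum_{i\in S}\Z\alpha_i$ in $X^\imath$. We write $\langle X\rangle_S$ and $\cL_S(X)$ for the $\U_S$-modules of Lemma~\ref{top}.

Let $\U(S)$ be the finite rank $2$-category defined by the Satake diagram $S$ itself. Weights are restricted to $S$ by discarding the $\Lambda_i$ with $i\notin S$. Restriction is injective on each coset $\Theta$.

\begin{Lemma}\label{window}
There is a graded isomorphism $\U_{S,\Theta}\cong\U(S)_{\Theta|_S}\otimes Z$, where $Z$ is a polynomial algebra on generators of positive degree. Thus $\U_{S,\Theta}$ depends only on $\Theta|_S$. It has the same cells and the same simple nilpotent modules as $\U(S)_{\Theta|_S}$.
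\end{Lemma}

\begin{proof}
The relations among strands with colors in $S$ involve a weight only through its restriction and through the scalars that normalize the bubbles. For two cosets with the same restriction, these scalars differ by constants, which are removed by rescaling cups and caps.

The Cartan matrix of $S$ is invertible. So for $j\notin S$ there are $c_{jk}\in\mathbb Q$ with $\sum_{k\in S}c_{jk}a_{ki}=a_{ji}$ for all $i\in S$. By (U2), the coefficients of $O_j(u)\prod_{k\in S}O_k(u)^{-c_{jk}}$ commute with all strands colored by $S$. Let $Z$ be the algebra that they generate. The isomorphism now follows from (U3). On a nilpotent module, the elements of $Z$ of positive degree generate a stable ideal contained in the radical. They therefore vanish on a simple one.
\end{proof}

\begin{Lemma}\label{finite}
Let $X$ be an object of a nilpotent $\U_S$-module. Then $\langle X\rangle_S$ has finitely many indecomposable objects, and only finitely many indecomposable $1$-morphisms act nontrivially on it. In particular, a simple nilpotent $\U_S$-module has an apex.
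\end{Lemma}

\begin{proof}
Let $X_m$ be the sum of the objects $FX$ over all words $F$ of length $m$ with colors in $S$. Choose $l$ such that the $l$th power of the dot vanishes on $X_1$. By (U1), a cyclotomic quiver Hecke algebra on $m$ strands maps unitally to the quotient of $\End(X_m)$ by the morphisms factoring through $\add(X_{m-2})$. Since $S$ is of finite type, this algebra is zero for $m\gg0$ \cite{KK}. Thus $X_m\in\add(X_{m-2})$ for $m\gg0$, which proves the first assertion.

We can now choose $l$ uniformly on $\langle X\rangle_S$, and repeat the argument in $\U_S/\Ann\langle X\rangle_S$. This quotient has finite-dimensional $2$-morphism spaces, and we conclude that it has finitely many indecomposable $1$-morphisms. By Lemma~\ref{degree}, non-isomorphic indecomposables that act nontrivially remain indecomposable and non-isomorphic in it. This proves the second assertion. A finite directed set has a greatest element, which gives the last one.
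\end{proof}

\begin{Lemma}\label{kills}
Let $\fC\subset\U_S$ be a sub-$2$-category which is full on $2$-morphisms and closed under summands. Let $\cN$ be a simple nilpotent $\fC$-module on which only finitely many indecomposables $F$ act nontrivially. If a $2$-ideal $K$ satisfies $K\cap\End(F)\subset\fm_F$ for all of these $F$, then $K$ annihilates $\cN$.
\end{Lemma}

\begin{proof}
The module $\cN$ has finitely many indecomposable objects. Hence $\fC/\Ann\cN$ has finite-dimensional $2$-morphism spaces and finitely many indecomposable $1$-morphisms, and its radical is nilpotent. By the hypothesis and Lemma~\ref{degree}, the image of $K$ contains no nonzero identity morphism. So it lies in the radical, and Lemma~\ref{nilideal} applies.
\end{proof}

\section{From windows to projective functors}

Throughout this section we fix a window $S$ and a coset $\Theta$. Our aim is to describe the cells of $\U_{S,\Theta}$ by means of classical Weyl groups.

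\subsection{The action on category $\cO$}
Let $C$ run over the special and generic cosets that meet $S$. Put $P_C=\{i\pm\hf\mid i\in S\cap C\}$ and $n_C=|P_C|$, and let $V_C$ have basis $v_p$, $p\in P_C$. Given $\bd=(d_C)$ with sum $d$, let $\mathfrak g=\mathfrak{so}_{2d+1}$, with natural module $\mathbb V$. Write $M(x)$ for the Verma module of highest weight $x-\rho$. Let $\cO_\bd$ be the sum of the blocks of category $\cO$ that contain the $M(x)$ with $x\in\prod_CP_C^{d_C}$. Its complexified Grothendieck group is
\[
T_\bd=\bigotimes_CV_C^{\otimes d_C}.
\]
The integral Weyl group $W_\bd$ has a factor of type $B_{d_C}$ for each special $C$, and a factor $\mathfrak S_{d_C}$ for each generic $C$. The blocks correspond to its orbits.

The category $\AB$ acts on $\cO$ with $E=\mathbb V\otimes-$ \cite{RS}. The dot is a shifted Casimir operator. Its eigenvalue is $\pm x_k+\hf$ on the subquotient $M(x\pm e_k)$ of $\mathbb V\otimes M(x)$, and $0$ on the subquotient $M(x)$. Hence $B_i$ preserves $\cO_\bd$ for $i\in S$. It acts on $T_\bd$ as $b_i+\delta_{i,0}$, where $b_i=f_i+e_{-i}$ is the derivation given by
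\[
v_{i-\hf}\mapsto v_{i+\hf},\qquad v_{-i+\hf}\mapsto v_{-i-\hf}.
\]
The series $\mathsf O(u)$ acts on $M(x)$ by the Perelomov--Popov formula
\begin{equation}\label{PP}
\Bigl(u+\hf\Bigr)\prod_k\frac{(u+\hf)^2-x_k^2}{(u-\hf)^2-x_k^2}.
\end{equation}
Indeed, this holds for $x=\rho$. It propagates to $\rho+\Z^d$ by the bubble slide relation of \cite[Section~2]{GRS}, and then to all $x$ by Zariski density. By Theorem~\ref{bridge}(3), the weight of $M(x)$ is therefore
\begin{equation}\label{weight}
\Lambda_0+\Lambda_{1/2}+\sum_k\varepsilon_{x_k}.
\end{equation}

These weights lie in a single coset, and they separate the blocks of $\cO_\bd$. Call $\bd$ \emph{adapted} to $\Theta$ if this coset has the same restriction to $S$ as $\Theta$. This prescribes each $d_C$ modulo $n_C$. We consider only adapted $\bd$, and say that $\bd$ is \emph{large} if all $d_C$ are.

Let $\fP_\bd$ be the $2$-category of projective functors between the blocks of $\cO_\bd$, with the natural transformations induced by maps of Harish-Chandra bimodules. Theorem~\ref{bridge} and Lemma~\ref{window} give a $2$-functor
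\[
\Phi=\Phi_\bd\colon\U_{S,\Theta}\longrightarrow\fP_\bd .
\]
Weights that belong to no block are sent to zero. By Bernstein and Gelfand \cite{BG}, the indecomposable projective functors between two blocks are indexed by the double cosets of their stabilizers. Their classes form a basis of $\End_{W_\bd}(T_\bd)$. We attach to each of them the longest element of its double coset.

\begin{Prop}\label{model}
\begin{itemize}
\item[(1)] Every indecomposable $1$-morphism of $\fP_\bd$ is a summand of the image of a word.
\item[(2)] The map $\Hom(F,G)\to\Hom(\Phi F,\Phi G)$ is surjective if $F$ and $G$ have the same parity.
\item[(3)] Any finite set of pairwise non-isomorphic indecomposables has nonzero, pairwise non-isomorphic images when $\bd$ is large.
\end{itemize}
\end{Prop}

\begin{proof}
For special $C$, let $V_C^\pm$ be the eigenspaces of $v_p\mapsto v_{-p}$, and put $\mathfrak k_C=\mathfrak{gl}(V_C^+)\oplus\mathfrak{gl}(V_C^-)$. For generic $C$, put $\mathfrak k_C=\mathfrak{gl}(V_C)$. The Lie algebra $\bigoplus\mathfrak k_C$ is generated by the $b_i$ and by the diagonal matrices that it contains. The latter act by a scalar on each block. By Schur--Weyl duality, the classes of words span $\End_{W_\bd}(T_\bd)$. This gives (1).

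For (2), we may assume that $F$ and $G$ are words. Let $m$ be the sum of their lengths, which is even. Every element of $\Hom(\Phi F,\Phi G)$ is a component of a transformation given by a $\mathfrak g$-invariant in $\mathbb V^{\otimes m}\otimes U(\mathfrak g)$. Since $m$ is even, this element is invariant under $O(2d+1)=SO(2d+1)\times\{\pm1\}$. By the first fundamental theorem, the invariants of $O(2d+1)$ in $\mathbb V^{\otimes m}\otimes S(\mathfrak g)$ are spanned by complete contractions. These are the principal symbols of dotted Brauer diagrams with bubbles. By induction on the PBW filtration, every invariant comes from $\AB$. Now apply Theorem~\ref{bridge}(2) to a projective generator of the source block.

For (3), fix a source $\lambda$. Let $\mathfrak g_S$ be the semisimple Lie algebra with Dynkin diagram $S$, and $\mathfrak n_S^-$ its negative part. Specialize (U4) at $q=1$. The $\imath$Serre relations have the Serre relations as their leading terms. So the complexified Grothendieck group of $\U_S1_\lambda$ is spanned by words that lift a monomial basis of $U(\mathfrak n_S^-)$. The given indecomposables lie in the span of those of length at most some $m$.

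Choose a dominant weight $\Lambda$ of $\mathfrak g_S$ with all coordinates at least $m$, whose class is the restriction of $\lambda-\Lambda_0-\Lambda_{1/2}$. Let $B_i$ act on $V(\Lambda)$ as $f_i+e_{-i}+\delta_{i,0}$. Our words take the highest weight vector to linearly independent vectors, because their leading components are the corresponding monomials in the $f_i$. For large $\bd$, the module $V(\Lambda)$ embeds in $T_\bd$, compatibly with these operators and with weights. Here, for a generic pair $\pm C$, it is restricted to a diagonal copy of $\mathfrak{sl}(V_C)$. Hence the images of the given indecomposables have linearly independent classes.
\end{proof}

By (2), the image of an indecomposable $F$ is indecomposable or zero. Moreover, if $\Phi F\cong\Phi G\neq0$ for indecomposables of the same parity, then $F\cong G$.

\begin{Cor}\label{orders}
If $\Phi F$ and $\Phi G$ are nonzero, then $F\le G$ if and only if $\Phi F\le\Phi G$. The same holds for $\le_L$ and $\le_R$. Each two-sided cell of $\U_{S,\Theta}$ is finite, and for large $\bd$ it maps bijectively onto a two-sided cell of $\fP_\bd$.
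\end{Cor}

\begin{proof}
Suppose $\Phi F\le_L\Phi G$. By Proposition~\ref{model}(1), there is $G'\ge_LF$ with $\Phi G'\cong\Phi G$. Then $\Phi G$ is a summand of $\Phi(G\,G'^*G')$, and $G\,G'^*G'$ has the parity of $G$. So $G$ is a summand of $G\,G'^*G'$, and $G\ge_LG'\ge_LF$. The other orders are treated in the same way, and the converses are clear. Thus a cell with nonzero image maps onto a cell, with fibers of size at most two. Proposition~\ref{model}(3) finishes the proof.
\end{proof}

The cells of $\fP_\bd$ are restrictions of the Kazhdan--Lusztig cells of $W_\bd$. We freely use the standard properties P1--P15 of cells and of the function $\mathbf a$ \cite[Chapters~14--15]{Lu2}. In particular, the following holds in $\U_S$, and hence in $\U$, together with its right-hand version:
\begin{equation}\label{P9}
F\le_LG\ \text{ and }\ G\le F\quad\Longrightarrow\quad G\le_LF.
\end{equation}

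\begin{Lemma}\label{parabolic}
Let $S\subset S'$, let $F\in\U_{S,\Theta}$ be indecomposable, and let $\bd'$ be large and adapted to the $S'$-coset containing $\Theta$. For each new position $p$, taken up to sign, let $c_p$ be the number of coordinates equal to $\pm p$ in the source block of $F$. Let $\bd$ be obtained by removing these coordinates. If $\Phi_\bd F$ corresponds to $w\in W_\bd$, then $\Phi_{\bd'}F$ corresponds to
\[
ww_0\in W_\bd\times\prod_p\mathfrak S_{c_p}\subset W_{\bd'},
\]
where $w_0$ is the longest element of $\prod_p\mathfrak S_{c_p}$.
\end{Lemma}

\begin{proof}
An indecomposable projective functor takes the dominant Verma module to an indecomposable projective module. Its double coset is read off from the lowest Verma module in the class of this projective \cite{BG}. The operators $b_i$ with $i\in S$ do not move the coordinates at new positions. So the class for $\bd'$ is obtained from the class for $\bd$ by appending these coordinates.
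\end{proof}

\subsection{The category attached to an $H$-cell}
Let $J$ be a two-sided cell of $\fP_\bd$, and let $\Gamma$ be the group that Lusztig attaches to its family \cite[Chapter~4]{Lu1}. It is an elementary abelian $2$-group. Let $H\subset J$ be a diagonal $H$-cell, consisting of endofunctors of a block $\lambda$, and let $D\in H$ correspond to the Duflo involution. Adjoin to $\fP_\bd$ a regular block with weights in the same coset of $\Z^d$. Let $\fP_J$ be the quotient by the largest $2$-ideal not containing $\id_D$, and put
\[
\fH=\add(\{1_\lambda\}\cup H)\subset\fP_J.
\]

\begin{Prop}\label{split}
There is a rigid $2$-category with two objects $\lambda$ and $\bullet$, whose endomorphism categories are $\fH$ and $\Vect_\Gamma$, with the following property. There is an indecomposable $U\colon\bullet\to\lambda$ such that $g\mapsto UgU^*$ is a bijection $\Gamma\to H$ taking $1$ to $D$.
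\end{Prop}

\begin{proof}
Let $\theta$ be translation from $\lambda$ to the regular block, so that $\theta^*\theta$ is a multiple of $1_\lambda$. Then $H'=\theta H\theta^*$ is a diagonal $H$-cell of $W_\bd$, with Duflo element $D'=\theta D\theta^*$. Projective endofunctors of the regular block are Soergel bimodules over the coinvariant algebra \cite{So,Ba}.

We use the following result of \cite[Sections~4--7]{MMMTZ}. In $\fP_J$, the object $D'$ is a separable Frobenius algebra. Its bimodules form a category equivalent to Lusztig's asymptotic category of $H'$, and the objects underlying the simple bimodules are the elements of $H'$, each occurring once. By \cite{BFO}, the asymptotic category consists of the $\Gamma$-equivariant vector bundles on $\Gamma/\Gamma'\times\Gamma/\Gamma'$, for some subgroup $\Gamma'$. Since $\Gamma'$ is a direct factor, this is $\Vect_{\Gamma/\Gamma'}\boxtimes\Rep\Gamma'\simeq\Vect_\Gamma$.

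Adjoin an object $\bullet$ whose $1$-morphisms are the left, right and two-sided $D'$-modules. Then $D'=U'U'^*$, where $U'$ is the regular right module, and $g\mapsto U'gU'^*$ is a bijection $\Gamma\to H'$. The indecomposable $U'$ is a summand of $D'U'$. Hence it is a summand of $\theta U$ for some indecomposable $U\colon\bullet\to\lambda$. By adjunction, $\End(\theta U)$ is a quotient of $\End(\theta)\otimes\End(U)$, so it is local. Thus $U'\cong\theta U$. It follows that the $UgU^*$ are the elements of $H$. We take the sub-$2$-category generated by $U$, $U^*$ and $\Gamma$, with all $2$-morphisms.
\end{proof}

Let $w_\lambda$ be the longest element of the stabilizer $W_\lambda$ of the block $\lambda$. It is the element attached to $1_\lambda$, and $\mathbf a(w_\lambda)$ is its length.

\begin{Prop}\label{bound}
The simple $\fH$-modules not annihilated by $D$ correspond bijectively to the pairs $(A,\psi)$ with $A\le\Gamma$ and $\psi\in H^2(A,\C^\times)$. Every indecomposable object $X$ of such a module satisfies
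\[
\dim\End(X)\ge\mathbf a(J)-\mathbf a(w_\lambda)+1.
\]
\end{Prop}

\begin{proof}
The unit of $\Vect_\Gamma$ is a summand of $U^*U$. By Lemma~\ref{corner}, applied at both objects, the modules in question correspond to the simple $\Vect_\Gamma$-modules. The radical of a $\Vect_\Gamma$-module is a stable ideal. So the simple ones are the indecomposable semisimple module categories, and these are classified by the pairs $(A,\psi)$ \cite{Os}.

The object $X$ is a summand of $UZ$ for a simple object $Z$ at $\bullet$, whose stabilizer is $A$. Adjunction gives a grading by $A$,
\[
\End(UZ)\cong\Hom(Z,U^*UZ)\cong\bigoplus_{g\in A}\Hom(Ug,U),
\]
with identity component $\End(U)$. For $g\ne1$, the indecomposables $Ug$ and $U$ are not isomorphic. So the product of two elements of degree $g$ lies in the radical of $\End(U)$. This radical and the components with $g\neq1$ therefore form an ideal of codimension one which is spanned by nilpotent elements. Hence $\End(UZ)$ is local, $X\cong UZ$, and
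\[
\dim\End(X)\ge\dim\End(U)=[U^*U:1]=[DD:D].
\]

Let $z$ be the Duflo involution, and let $h_{z,z,z}(v)$ be the structure constant of the Kazhdan--Lusztig basis. It has degree $\mathbf a(J)$. Dividing it by the balanced Poincar\'e polynomial of $W_\lambda$ gives a Laurent polynomial $h(v)$ of degree $e=\mathbf a(J)-\mathbf a(w_\lambda)$, and $[DD:D]=h(1)$. On the partial flag variety of type $W_\lambda$, the polynomial $h(v)$ is the graded multiplicity of the intersection complex of $z$ in its convolution square. The convolution map is projective. By the relative hard Lefschetz theorem \cite{BBD}, the coefficients of $v^e,v^{e-2},\dots,v^{-e}$ in $h(v)$ are all positive. Thus $h(1)\ge e+1$.
\end{proof}

\section{Two-sided cells}

We now label the cells by symbols, first in a fixed window and then in the limit.

\subsection{Finite rank}
Let $C$ be special, and write $n=n_C$ and $r=\lfloor n/2\rfloor$. The simple $\mathfrak k_C$-modules $L(\alpha,\beta)$ in $V_C^{\otimes d_C}$ are indexed by the bipartitions of $d_C$ in which $\alpha$ has at most $n-r$ parts and $\beta$ has at most $r$ parts. Each is paired with the Weyl group representation having the same index.

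We recall some facts from \cite[Chapters~4--5]{Lu1}. The symbol of $(\alpha,\beta)$ has the entries
\[
\alpha_j+r+1-j\quad(1\le j\le r+1),\qquad \beta_j+r-j\quad(1\le j\le r).
\]
Two representations lie in the same family if and only if their symbols have the same multiset of entries. If $2k+1$ entries occur exactly once, then the group of the family is $(\Z/2)^k$. In the special member of a family, the entries in decreasing order come alternately from $\alpha$ and $\beta$.

For even $n$, we discard the entry $\alpha_{r+1}=0$. In both cases there remain $n$ entries $z_1\ge\dots\ge z_n$ with $z_j>z_{j+2}$. Put $\chi_j=z_j-z_{j+1}$. For the special member,
\begin{equation}\label{special}
\chi_{2j-1}=\alpha_j-\beta_j+1,\qquad\chi_{2j}=\beta_j-\alpha_{j+1}.
\end{equation}
If $z_n>0$, then $k=\lfloor n/2\rfloor-\#\{j\mid\chi_j=0\}$. For generic $C$, a family consists of one partition. We let $\chi$ be the associated dominant weight of $\mathfrak{sl}(V_C)$, and put $k=0$.

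\begin{Prop}\label{fincells}
The two-sided cells of $\U(S)$ correspond bijectively to the tuples $(\chi_C)$ with $\chi_C\in\N^{n_C-1}$, where $\chi_C$ has no two adjacent zeros if $C$ is special. For large $\bd$, the group of the cell is $(\Z/2)^k$, where $k$ is the sum of the numbers above over all $C$. Its diagonal $H$-cells have $2^k$ elements.
\end{Prop}

\begin{proof}
For each simple constituent $L$ of $T_\bd$, there is a greatest cell of $\fP_\bd$ acting nontrivially on $L$. Two constituents give the same cell exactly when they lie in the same family, and every cell arises in this way. By Corollary~\ref{orders}, the preimage of this cell is the greatest cell of $\U_{S,\Theta}$ acting nontrivially on $L$. It therefore depends only on $L$ as a module over the Grothendieck ring of $\U_{S,\Theta}$.

Tensoring with $\det V_C$ does not change this module. It replaces $d_C$ by $d_C+n_C$ and adds $1$ to every $z_j$. So the tuple $(\chi_C)$ attached to a cell does not depend on $\bd$. Conversely, a tuple determines the residues of the $d_C$ modulo $n_C$, hence the restricted coset, and it determines one family for each large adapted $\bd$. The remaining assertions follow from Corollary~\ref{orders} and Proposition~\ref{split}.
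\end{proof}

\subsection{Infinite rank}
When an element of a parabolic subgroup is regarded as an element of the whole group, the special representation of its cell changes by truncated induction \cite[Chapters~4--5]{Lu1}. In our labeling the longest element belongs to the trivial representation, which differs from Lusztig's convention by the sign character. In the situation of Lemma~\ref{parabolic}, the rule for one factor $\mathfrak S_c$ is then
\begin{equation}\label{jind}
(\alpha,\beta)\longmapsto\bigl(\alpha\cup(\lfloor c/2\rfloor),\ \beta\cup(\lceil c/2\rceil)\bigr)
\end{equation}
in type $B$. In type $A$, one inserts a part equal to $c$.

\begin{Prop}\label{infcells}
The two-sided cells of $\U$ correspond bijectively to the labels $\bchi$. A cell has even weights if and only if its label is even. Each cell contains a diagonal $H$-cell with $2^{k(\bchi)}$ elements which is already an $H$-cell of some $\U_S$.
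\end{Prop}

\begin{proof}
\emph{The label of a $1$-morphism.} Let $F$ be indecomposable with source $\lambda$. Consider the windows $S\supset\{0,\pm\hf\}$ such that $F\in\U_S$ and $\lambda_i=0$ for $i\notin S$. Take $\bd$ large.

Let $C$ be special. Let $c=c_C$ be the number of coordinates of the source block at the two outermost positions of $P_C$, and let $(\alpha,\beta)$ be the special bipartition of $F$. Put
\[
\dot\alpha_j=\alpha_j-\lfloor c/2\rfloor\quad(j\le n-r),\qquad\dot\beta_j=\beta_j-\lceil c/2\rceil\quad(j\le r).
\]
Replacing $d_C$ by $d_C+n$ adds $2$ to $c$ and $1$ to every part. So $\dot\alpha$, $\dot\beta$ and the parity of $c$ do not depend on $\bd$.

If $S\cap C$ is extended by one node at each end, then the new pair of positions again carries $c$ coordinates, because $\lambda_i=0$ for $i\notin S$. By Lemma~\ref{parabolic} and \eqref{jind}, a zero is inserted into each of $\dot\alpha$ and $\dot\beta$. After enough extensions, both sequences have a long run of zeros in the middle. By \eqref{special}, the $\chi_j$ alternate between $0$ and $1$ along this run, and further extensions only lengthen it. Thus $\chi_j$ and $\chi_{n-j}$ stabilize to tails $\chi^+_j$ and $\chi^-_j$. Counting the entries $z_j$ that occur once, and noting that the middle zeros of $\chi$ have even index exactly when $c$ is even, we obtain
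\begin{equation}\label{singles}
s(\chi^+)+s(\chi^-)=n-2\,\#\{j\mid\chi_j=0\},\qquad s(\chi^+)\equiv c+1\pmod 2.
\end{equation}
The number $n$ is even for $C=\Z$ and odd for $C=\hf+\Z$. This gives the tails $\chi_0^\pm$ and $\chi_{1/2}^\pm$, with the required parities.

For generic $C$, the part of $X^\imath$ indexed by $\pm C$ is $X_C$. Let $\nu_C\in X_C$ be the weight that restricts to $\chi_C$ and is congruent to this component of $\lambda$ modulo the $\alpha_i$, $i\in S$. By the type $A$ rule, enlarging $S$ replaces $\nu_C$ by a Weyl group conjugate. Let $o_C$ be its orbit. We have now attached a label to $F$. It depends only on the cell of $F$, since any relation $F\le G$ holds in some window.

Let $i_C$ be the least positive element of $C\setminus S$. By \eqref{weight}, the part of $\lambda$ indexed by the special cosets is
\begin{equation}\label{fullweight}
\Lambda_0+\Lambda_{1/2}+\sum_{x_k\in\hf\Z}\varepsilon_{x_k}-\sum_{C\text{ special}}c_C\Lambda_{i_C},
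\end{equation}
where $x$ belongs to the source block. Together with \eqref{singles}, this shows that $\lambda$ is even exactly when the label is even.

\emph{Injectivity.} Suppose that $F$ and $G$ have the same label. In a large window they have the same $\dot\alpha$, $\dot\beta$ and $\nu_C$, and the same parities of the $c_C$. Choose $\bd$ for each of them so that the $c_C$ agree. Then their special bipartitions agree. By \eqref{fullweight}, their sources lie in one coset $\Theta$. By Proposition~\ref{fincells}, they lie in one cell.

\emph{Surjectivity.} Given a label, the parity conditions allow each pair of tails to be glued along a long alternating run, in a large window. For generic $C$, choose a representative of $o_C$ that is dominant on this window. Proposition~\ref{fincells} gives a cell of $\U(S)$. Realize it for some large $\bd$, and put $c_C=\alpha_j+\beta_j$ for $j$ in the middle run. Lift the source weight of one of its elements to $X^\imath$, using \eqref{fullweight} and the cosets of the chosen representatives. Lemma~\ref{window} gives a $1$-morphism of $\U$. By \eqref{jind}, it has the prescribed label.

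\emph{The $H$-cells.} By \eqref{singles}, the integer $k$ of Proposition~\ref{fincells} equals $k(\bchi)$ for all large windows. Choose a diagonal $H$-cell in one such window. It is contained in a diagonal $H$-cell of each larger window, and both have $2^{k(\bchi)}$ elements. So it is an $H$-cell of $\U$.
\end{proof}

\begin{Lemma}\label{far}
Let $G$ be an indecomposable $1$-morphism of $\U$. For almost all $i$, no summand of $B_iG$ lies in the two-sided cell of $G$.
\end{Lemma}

\begin{proof}
Let $\mu$ be the target of $G$, and choose $S\supset\{0,\pm\hf\}$ with $G\in\U_S$. Suppose that $\mu_i=0$ and that $i,i\pm1\notin S$. Take any window $S'\supset S\cup\{i\}$ and a large $\bd'$. The new positions $i\pm\hf$ carry the same number $c\geq1$ of coordinates. The functor $B_i$ moves only these $2c$ coordinates, and $G$ does not move them.

As in Lemma~\ref{parabolic}, the element attached to $\Phi(B_iG)$ is obtained from that of $\Phi G$ by changing only its component in the parabolic factor $\mathfrak S_{2c}$. The longest element of $\mathfrak S_c\times\mathfrak S_c$ is replaced by an element whose descent set on one side contains the generators of $\mathfrak S_{c+1}\times\mathfrak S_{c-1}$, or of $\mathfrak S_{c-1}\times\mathfrak S_{c+1}$. The function $\mathbf a$ can be computed in parabolic subgroups, and $\binom{c+1}2+\binom{c-1}2>2\binom c2$. So $\mathbf a$ increases strictly. Since $S'$ was arbitrary, the lemma follows.
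\end{proof}

\section{The classification}

We first classify the simple modules with a given apex, and then show that an apex always exists.

\subsection{Reduction to an $H$-cell}
Let $\U'$ be either $\U_S$ or $\U$, and let $J$ be a two-sided cell of $\U'$. In the first case, let $H\subset J$ be any diagonal $H$-cell. In the second case, choose $H$ and $S$ as in Proposition~\ref{infcells}. Take $\bd$ so large that $\Phi$ is injective on the two-sided cell of $\U_S$ containing $H$. We identify $H$ with its image, and use the notation $\lambda$, $D$, $\Gamma$, $U$ and $\fH$ of Section~4.2.

\begin{Prop}\label{reduction}
The assignment $\cM\mapsto\add(D\cM_\lambda)$ is a bijection from simple nilpotent $\U'$-modules with apex $J$ to simple $\fH$-modules not annihilated by $D$.
\end{Prop}

\begin{proof}
Let $\overline\U$ be the quotient of $\U'$ by the identities of all $G\not\le J$. The modules with apex $J$ are the $\overline\U$-modules not annihilated by $D$. By \eqref{P9}, every indecomposable summand of $DFD$ that survives in $\overline\U$ lies in $H$. Conversely, each $G\in H$ is a summand of $DGD$, because $D$ is the Duflo element. So Corollary~\ref{sandwich} applies to
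\[
\fB=\add(\{1_\lambda\}\cup H)\subset\overline\U .
\]

We claim that this correspondence matches nilpotent modules. One direction is Lemma~\ref{degree}. For the other, let $\cN$ be a simple nilpotent $\fB$-module. The objects of the associated $\overline\U$-module are summands of sums of objects $FDY$ with $Y\in\cN$. By \eqref{mate}, a $2$-morphism of large degree acts on $FDY$ through a morphism of $\fB$ of large degree, and hence as zero. In $\overline\U$, the $1$-morphism $FD$ is a sum of elements of $J$. So Lemma~\ref{far} shows that $B_iFDY=0$ for almost all $i$. This proves the claim.

It remains to compare $\fB$ with $\fH$. Let $\widetilde\fB=\add\{1_\lambda,DFD\}\subset\U_S$, where $F$ runs over $\U_S(\lambda,\lambda)$. There are essentially surjective monoidal functors
\[
\fB\longleftarrow\widetilde\fB\longrightarrow\fH .
\]
Each annihilates exactly the indecomposables outside $\{1_\lambda\}\cup H$. The first functor is full.

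To see that the second is full, note that $UghU^*$ is a summand of the product of $UgU^*$ and $UhU^*$. So parity defines a homomorphism $\Gamma\to\Z/2$. Since $DD$ is even, $U^*U$ is a sum of even elements of $\Gamma$. Therefore
\[
\Hom(UgU^*,UhU^*)\cong\Hom(U^*Ug,\,hU^*U)
\]
vanishes when $g$ and $h$ have different parities. In the same way, there are no morphisms between $1_\lambda$ and $UgU^*$ for odd $g$. Fullness now follows from Proposition~\ref{model}(2).

Thus $\fB$ and $\fH$ are quotients of $\widetilde\fB$. The first kernel is homogeneous, and the second contains all morphisms of large degree. So both meet $\End(F)$ inside $\fm_F$ for $F\in\{1_\lambda\}\cup H$. By Lemma~\ref{kills}, a simple nilpotent module over either quotient descends to the other. All $\fH$-modules are nilpotent, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Cfin}]
Take a window $S$ with $n-1$ elements in one special coset. By Lemmas~\ref{window} and~\ref{finite}, every simple nilpotent $\U(S)$-module has an apex. Now apply Propositions~\ref{fincells}, \ref{reduction} and~\ref{bound}.
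\end{proof}

\subsection{Existence of the apex}

\begin{Theorem}\label{apex}
Let $\cM$ be a simple nilpotent $\U$-module, and let $X\in\cM_\lambda$ be indecomposable. Suppose that $1_\lambda\le F_0<F_1<\dots<F_m$ and that $F_m$ acts nontrivially on $\cM$. Then
\[
m<\dim\End(X).
\]
Consequently, $\cM$ has an apex.
\end{Theorem}

\begin{proof}
Since $\cM$ is simple, $X$ is a summand of $GF_mG'X$ for some $G$ and $G'$. Choose a window $S$ such that $\U_S$ contains these $1$-morphisms and the relations $1_\lambda\le F_0\le\dots\le F_m$ hold in $\U_S$. Those that are strict in $\U$ are also strict in $\U_S$. Then $F_m$ acts nontrivially on $\cN=\cL_S(X)$. By Lemma~\ref{finite}, $\cN$ has an apex $J\ge F_m$.

Take $\bd$ large. The function $\mathbf a$ increases strictly along strict inequalities of cells. So Corollary~\ref{orders} gives
\[
\mathbf a(\Phi J)\ge\mathbf a(w_\lambda)+m .
\]

The subcategory $\add(J\cN)$ is a nonzero submodule, so it is all of $\cN$. Hence $X$ is a summand of $FY$ for some $F\in J$ with target $\lambda$. Let $H$ be the diagonal $H$-cell in the right cell of $F$, and let $D$ be its Duflo element. Then $F$ is a summand of $DF$, so $X\in\add(D\cN_\lambda)$. By Propositions~\ref{reduction} and~\ref{bound},
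\[
\dim\End_\cM(X)\ge\dim\End_\cN(X)\ge\mathbf a(\Phi J)-\mathbf a(w_\lambda)+1\ge m+1 .
\]

The cells acting nontrivially on $\cM$ form a directed set containing the cell of $1_\lambda$. By the bound, this set has a maximal element, which is then its greatest element.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
Theorem~\ref{apex} and Propositions~\ref{infcells}, \ref{reduction} and~\ref{bound} give the classification in infinite rank.

\begin{Theorem}\label{infinite}
The simple nilpotent $\U$-modules correspond bijectively to the triples $(\bchi,A,\psi)$, where $\bchi$ is a label, $A\le(\Z/2)^{k(\bchi)}$ and $\psi\in H^2(A,\C^\times)$. Here $\bchi$ is the label of the apex.\qed
\end{Theorem}

The weights of a simple module all have the same parity. By Theorem~\ref{bridge} and Proposition~\ref{infcells}, the simple $\AB$-modules are those with even label. The group $H^2((\Z/2)^j,\C^\times)$ has order $2^{\binom j2}$. By the $q$-binomial theorem, the number of pairs $(A,\psi)$ is
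\[
\sum_{j=0}^k\binom kj_{\!2}2^{\binom j2}=\prod_{j=0}^{k-1}(2^j+1).
\]
This completes the proof of Theorem~\ref{A}.\qed

\section{Orthosymplectic Lie superalgebras}

In this last section we show that the apex controls the relations satisfied by a simple module, and then locate the apex in the representation theory of $\mathfrak{osp}(M|2N)$.

\begin{Prop}\label{annihilator}
Let $\cM$ be a simple $\AB$-module with apex $J$, and let $\mathcal R$ be any $\AB$-module on which $J$ acts nontrivially. Then every morphism of $\AB$ that acts as zero on $\mathcal R$ acts as zero on $\cM$.
\end{Prop}

\begin{proof}
Suppose that $f$ acts as zero on $\mathcal R$ and that $f_X\ne0$ for some indecomposable $X\in\cM$. Some component $f'_X\colon FX\to GX$ between two words is nonzero, so it generates $\id_X$. This involves only finitely many colors. Hence $f'_X$ is nonzero in $\cL_S(X)$ for some window $S$.

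The apex $J'$ of $\cL_S(X)$ acts nontrivially on $\cM$. So $J'\le J$ in $\U$, and $J'$ acts nontrivially on some $Y\in\mathcal R$. By Lemma~\ref{finite}, $\langle Y\rangle_S$ has finitely many indecomposable objects. By Theorem~\ref{bridge}(2), there is a $2$-morphism $g\colon F\to G$ of $\U$ that agrees with $f'$ on $X$ and on $\langle Y\rangle_S$. Thus $g$ lies in the $2$-ideal $K=\Ann\langle Y\rangle_S$ of $\U_S$.

Every indecomposable below $J'$ acts nontrivially on $\langle Y\rangle_S$. By Lemmas~\ref{degree} and~\ref{kills}, $K$ annihilates $\cL_S(X)$. This contradicts the fact that $g_X=f'_X$ is nonzero there.
\end{proof}

In particular, simple $\AB$-modules with the same label have the same annihilator.

\begin{proof}[Proof of Theorem~\ref{B}]
Let $J$ be the apex of $\cM$. The poles of the function $o(u)$ in Theorem~\ref{bridge}(3) are eigenvalues of the dot, and $o(u)o(-u)=\frac14-u^2$ \cite[Sections~2 and~4]{GRS}. So the weights of $\cM$ have no generic component. The generic colors act as zero, and hence all the orbits $o_C$ in the label of $J$ are $\{0\}$. Since the label is even, \eqref{singles} shows that the two numbers $c_C$ have the same parity. Put $\eta=1$ if they are even, and $\eta=0$ if they are odd.

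Work in a large window $S\subset\hf\Z$. For each special $C$, let $m_C$ be the sum of the positive entries of $\dot\alpha$ and $\dot\beta$, and let $-N_C$ be the sum of their negative entries. These numbers depend only on the label. Put
\[
M=\eta+2\sum_Cm_C,\qquad N=\sum_CN_C.
\]
Let $\mathcal R$ be the BGG category of $\mathfrak{osp}(M|2N)$. It is an $\AB$-module under tensoring with the natural supermodule; see \cite{LZ}. By Proposition~\ref{annihilator}, it suffices to show that $J$ acts nontrivially on $\mathcal R$.

Consider the Verma supermodules with $\rho$-shifted highest weights $(x|y)$, where $x\in\prod_CP_C^{m_C}$ and $y\in\prod_CP_C^{N_C}$. As in Section~4.1 and \cite{BW}, their classes span
\[
T'=\bigotimes_CV_C^{\otimes m_C}\otimes(V_C^*)^{\otimes N_C},
\]
and $B_i$ acts on $T'$ as $b_i+\eta\delta_{i,0}$. The proof of \eqref{PP} gives the same formula here, with the prefactor $u-\hf+\eta$ and with an inverted factor for each $y_l$. Hence the weight of such a Verma supermodule is
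\begin{equation}\label{superweight}
\eta(\Lambda_0+\Lambda_{1/2})+\sum_k\varepsilon_{x_k}-\sum_l\varepsilon_{y_l}.
\end{equation}

On the other hand, $J$ acts nontrivially on the special constituent $L=\bigotimes_CL(\alpha,\beta)$ of $T_\bd$. For each $C$,
\[
L(\alpha,\beta)=L(\dot\alpha,\dot\beta)\otimes(\det V_C)^{\lfloor c_C/2\rfloor}\otimes(\det V_C^-)^{1-\eta},
\]
and $L'=\bigotimes_CL(\dot\alpha,\dot\beta)$ is a constituent of $T'$. The $b_i$ are traceless on $V_C$ and on $V_C^-$, except that $b_0$ has trace $-1$ on $V_\Z^-$. So the operators $b_i+\delta_{i,0}$ on $L$ correspond to the operators $b_i+\eta\delta_{i,0}$ on $L'$.

Finally, we compare weights. Since $\varepsilon_0=2\Lambda_{1/2}$ and $2\Lambda_0=0$ in $X^\imath$, the determinant factors have total weight
\[
\sum_Cc_C\Lambda_{i_C}-(1-\eta)(\Lambda_0+\Lambda_{1/2}).
\]
Thus the weights \eqref{fullweight} on $L$ agree with the weights \eqref{superweight} on $L'$. It follows that $L$ and $L'$ are isomorphic modules over the Grothendieck ring of $\U_S$, and $J$ acts nontrivially on $\mathcal R$.

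The last assertion of the theorem holds because the Schur functor of the rectangle with $M+1$ rows and $2N+1$ columns vanishes on $\C^{M|2N}$.
\end{proof}

\end{document}
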